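\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem*{definition*}{Definition}
\newtheorem*{namedtheorem}{\theoremname}
\newcommand{\theoremname}{}
\newenvironment{named}[1]{\renewcommand{\theoremname}{#1}\begin{namedtheorem}}{\end{namedtheorem}}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\id}{\mathrm{id}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\eps}{\varepsilon}

\title{Existence of quasiregular curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

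\begin{document}

\begin{abstract}
Let $\omega$ be a closed $n$-form, $n\ge3$, which is nowhere divisible by a covector. Examples are the powers of a symplectic form below the top degree and the calibrations of special holonomy.

Suppose that the target $N$ is closed and simply connected, and that either $N$ is formal or $n\le4$. We prove that a non-constant quasiregular $\omega$-curve $\R^n\to N$ exists if and only if some graded algebra homomorphism $H^*(N;\R)\to\bigwedge^*\R^n$ is non-zero on $[\omega]$. This is the converse of the Liouville theorems of Pankka and Heikkil\"a. When entire curves exist, they are dense among all continuous maps.

We also prove, for an arbitrary target, that every continuous map from a closed $n$-manifold with positive $\omega$-degree is a uniform limit of quasiregular $\omega$-curves.
\end{abstract}

\maketitle

\section{Introduction}

A central question on quasiregular mappings is which closed $n$-manifolds receive a non-constant quasiregular map from $\R^n$. Prywes \cite{Pr} bounded the Betti numbers of such a manifold, and Heikkil\"a and Pankka \cite{HP} embedded its real cohomology into $\bigwedge^*\R^n$. Together with the branched covers of Piergallini and Zuddas \cite{PZ}, this settles the simply connected case in dimension four up to homeomorphism; see \cite{MP} for a survey. In this article we consider the same question for quasiregular curves. We show that, for a large class of forms, the known obstructions are the only ones.

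Let $M$ be an oriented Riemannian $n$-manifold, and let $\omega$ be a smooth closed non-vanishing $n$-form on a Riemannian $m$-manifold $N$. Following Pankka \cite{Pa}, a continuous map $f\in W^{1,n}_{\mathrm{loc}}(M,N)$ is a \emph{quasiregular $\omega$-curve} if, for some $K\ge1$,
\[
(\norm{\omega}\circ f)\norm{Df}^n\le K\,(\star f^*\omega)
\]
almost everywhere, where $\norm{\omega}$ is the comass. The notion originates in the pseudoholomorphic vectors of Iwaniec, Verchota, and Vogel \cite{IVV}. A curve is \emph{entire} if $M=\R^n$.

Two Liouville theorems restrict entire curves into a closed manifold $N$. By \cite[Theorem 1.7]{Pa}, they are constant if $\omega$ is exact. By Heikkil\"a's theorem \cite{He}, an entire curve of infinite energy yields a graded algebra homomorphism
\begin{equation}\label{eq:Phi}
\Phi\colon H^*(N;\R)\to{\textstyle\bigwedge^*}\R^n\qquad\text{with}\qquad\Phi[\omega]\ne0 .
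\end{equation}
Much less is known about existence. The examples that we are aware of for $n\ge3$ are assembled from quasiregular mappings, by taking products \cite{He} or by mapping onto a calibrated submanifold that is already known to be quasiregularly elliptic, as in the work of Ikonen and Pim \cite{IP}. We construct curves from homotopy data alone, under the following pointwise condition.

\begin{definition*}
An $n$-form $\omega$ on $N$ is \emph{indivisible} if $\xi\wedge\omega_y\ne0$ for every $y\in N$ and every non-zero covector $\xi\in T_y^*N$.
\end{definition*}

\begin{example}
If $\kappa$ is a symplectic form on a $2d$-manifold, then $\kappa^k$ is indivisible for $1\le k<d$. The form $\pi_1^*\vol_{N_1}+\pi_2^*\vol_{N_2}$ on a product of two $n$-manifolds is indivisible. So is every non-zero parallel $n$-form, $n<m$, on an $m$-manifold with irreducible holonomy, since the divisors form an invariant subspace. This covers the special Lagrangian, associative, coassociative, Cayley, and quaternionic calibrations.
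\end{example}

\emph{From now on $n\ge3$ and $\omega$ is a closed indivisible $n$-form on $N$}, unless stated otherwise. We call a Lipschitz map $f$ \emph{positive} if $\star f^*\omega\ge c$ almost everywhere for some constant $c>0$. A positive map with relatively compact image is a quasiregular $\omega$-curve.

\subsection{Entire curves}

Our main result is a converse of the Liouville theorems.

\begin{theorem}\label{thm:entire}
Let $N$ be closed and simply connected. Suppose that $N$ is formal or that $n\le4$. Then the following are equivalent.
\begin{enumerate}
\item There is a non-constant quasiregular $\omega$-curve $\R^n\to N$.
\item There is a graded algebra homomorphism $\Phi$ as in \eqref{eq:Phi}.
\item Every continuous map $\R^n\to N$ is a locally uniform limit of positive, and hence quasiregular, $\omega$-curves $\R^n\to N$.
\end{enumerate}
\end{theorem}

Thus entire curves are either all constant or dense, and the cohomology ring decides which. Formality is meant in the sense of Sullivan; closed K\"ahler manifolds are formal \cite{DGMS}. Targets with finite fundamental group are handled by passing to the universal cover.

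\begin{example}
Let $N$ be a smooth complete intersection of complex dimension $d$, with Fubini--Study form $\kappa$, and let $2\le k<d$. Sending $[\kappa]$ to the standard symplectic form of $\R^{2k}$ and the primitive middle cohomology to zero defines a homomorphism $\Phi$. Hence entire quasiregular $\kappa^k$-curves are dense. This holds even for general hypersurfaces of high degree, which receive no non-constant holomorphic map from $\C$ \cite{Br} and, by \cite{Pr}, no non-constant quasiregular map from $\R^{2d}$.
\end{example}

\subsection{Approximation by quasiregular curves}

Theorem \ref{thm:entire} rests on an approximation theorem, in which $N$ is arbitrary.

\begin{theorem}\label{thm:approx}
In each of the following cases, $f\colon M\to N$ is a uniform limit of positive quasiregular $\omega$-curves.
\begin{enumerate}
\item $M$ is compact and connected, $f$ is continuous, and either $\partial M\ne\emptyset$ or $\langle f^*[\omega],[M]\rangle>0$.
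\item $M=\R^n$, $f$ is Lipschitz with relatively compact image, and there are $R,c>0$ such that $\int_Qf^*\omega\ge c$ for every cube $Q$ of the grid $R\Z^n$.
\end{enumerate}
\end{theorem}

A non-constant curve from a closed manifold has positive $\omega$-degree. So (1) determines exactly which homotopy classes contain such curves. In particular, it identifies the classes of quasiregular spheres, whose study is proposed in \cite{IP}, when the distortion is unrestricted. Since $\pi_3(N)\to H_3(N;\Z)$ is onto for simply connected $N$, we obtain the following.

\begin{corollary}
Let $N$ be closed and simply connected, and let $n=3$. If $\omega$ is not exact, there is a non-constant quasiregular $\omega$-curve $S^3\to N$, and entire curves are dense. This applies to the special Lagrangian calibration of every simply connected Calabi--Yau threefold and to the associative calibration of every simply connected closed manifold with holonomy $G_2$.
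\end{corollary}

\begin{remark}
Indivisibility cannot be weakened for forms with constant coefficients on $\R^m$. Suppose $\omega=dx_1\wedge\alpha$ and $f$ is a quasiregular $\omega$-curve. By Stokes' theorem, $f^*\omega$ integrates to zero over each relatively compact component of $\{f_1>t\}$. Hence $f_1$ satisfies the maximum principle, and Theorem \ref{thm:approx} fails for $M$ a ball.
\end{remark}

\begin{remark}
A divisible form may have non-constant closed positive multiples. These have the same curves and give further obstructions. For example, \cite[Remark 1.5]{Pa} asks whether there are non-constant entire curves for the Hodge dual $\omega=r\,dr\wedge(d\theta+dt/2)$ of the Heisenberg contact form on $\R^3$. There are none. For $g=(1+r^2)^{-1/2}$ and $\tau=(1-g)\,d\theta-g\,dt/2$, we have $d\tau=g^3\omega$ and $\norm{\tau}^2/\norm{d\tau}$ is bounded, so \cite[Remark 3.2]{Pa} applies.
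\end{remark}

We do not estimate the distortion of our curves. By the limit theorem of \cite{Pa}, it is in general unbounded along an approximating sequence. Volume forms are divisible, so our results say nothing about quasiregular mappings. We also do not decide whether (2) implies (1) in Theorem \ref{thm:entire} for non-formal targets when $n\ge5$.

\subsection{Filling}

The geometric core of the article is a boundary value problem. A \emph{sheet} is a smooth map $u\colon S\to N$ with $u^*\omega>0$, where $S$ is an open subset of $\R^n$ or, more generally, an oriented affine $n$-manifold. A sheet is \emph{generic} if, at each point, the contraction of $\omega$ with some tangent $(n-2)$-plane of the sheet is a $2$-form of rank at least four.

\begin{theorem}\label{thm:fill}
Let $W$ be a compact connected oriented triangulated PL $n$-manifold and let $f\colon W\to N$ be continuous. Suppose that the restriction of $f$ to each $n$-simplex extends to a generic sheet for one of the two orientations. If $\int_Wf^*\omega>0$, then there is a positive map $W\to N$ which agrees with $f$ on $\partial W$.
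\end{theorem}

For $n=2$ and symplectic $\omega$, positive surfaces come from Gromov's $h$-principle for symplectic immersions \cite[Section 3.4]{Gr}. In higher dimensions smooth maps do not suffice. For instance, a smooth positive map for $\kappa^2$ makes its domain symplectic. Our maps have branch-type singularities.

The proof cuts the negative simplices into small pieces. For each piece, we take an equal amount of area from a positive simplex and move it until it covers the piece. The two copies then cancel. This is in the spirit of the constructions of branched covers by Alexander \cite{Al} and Edmonds \cite{Ed}. The new points are that indivisibility allows area to be moved in any direction with almost no loss, and that a thin duplicate of the path of motion lets us cancel without changing the domain. We also use Moser's method \cite{Mo} and Thurston's jiggling \cite{Th}. To pass from $\Phi$ to a Lipschitz map we use Manin's shadowing principle \cite{Ma}, as Berdnikov, Guth, and Manin \cite{BGM} do for maps of positive asymptotic degree.

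Section \ref{sec:local} contains local constructions and Section \ref{sec:transport} the transport of area. Theorems \ref{thm:fill}, \ref{thm:approx}, and \ref{thm:entire} are proved in Sections \ref{sec:fill}, \ref{sec:approx}, and \ref{sec:entire}.

\section{Positive frames and local modifications}\label{sec:local}

A \emph{frame} at $y$ is a linear map $A\colon\R^n\to T_yN$. We write $\omega(A)=\omega(Ae_1,\dots,Ae_n)$ and call $A$ \emph{positive} if $\omega(A)>0$. In this case we define $A^\dagger\colon T_yN\to\R^n$ by
\[
\omega(A)\,(A^\dagger v)_i=\omega(Ae_1,\dots,Ae_{i-1},v,Ae_{i+1},\dots,Ae_n).
\]
Then $A^\dagger A=I$. The kernel of $A^\dagger$ consists of the vectors $v$ for which $\iota_v\omega$ vanishes on the image of $A$.

Put $\Omega_A=\omega(Ae_1,\dots,Ae_{n-2},\cdot,\cdot)$. This $2$-form is the direct sum of an area form on the span of $Ae_{n-1},Ae_n$ and of its restriction to $\ker A^\dagger$. So $\Omega_A$ has rank at least four exactly when this restriction is non-zero.

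The positive frames at $y$ form a principal $GL_n^+$-bundle over the positive oriented $n$-planes, and $A^\dagger dA$ is a connection form on it. The \emph{holonomy} of a loop $A_s$, $0\le s\le1$, of positive frames is the matrix $g_1$, where $\dot g_s=-A_s^\dagger\dot A_sg_s$ and $g_0=I$. Indivisibility enters only through the next lemma.

\begin{lemma}\label{lem:hol}
Let $A_0$ be a positive frame at $y$.
\begin{enumerate}
\item There are null-homotopic loops of positive frames, based at $A_0$, whose holonomies $g_1,\dots,g_l$ satisfy $\sum_i\operatorname{im}(I-g_i^{-1})=\R^n$.
\item The polynomial $A\mapsto\Omega_A\wedge\Omega_A$ on frames at $y$ is not identically zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A$ be positive and $X,Y\in\ker A^\dagger$. Let $b_A(Y,X)$ be the antisymmetric matrix whose $(i,j)$ entry is obtained from $\omega(A)$ by putting $Y$ in the $i$th and $X$ in the $j$th slot, and dividing by $\omega(A)$. The horizontal vectors at $A$ are the sums of maps $X\eta^\top$ with $X\in\ker A^\dagger$ and $\eta\in\R^n$. The derivative of $A^\dagger$ in such a direction satisfies
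\begin{equation}\label{eq:dagger}
(D_{X\eta^\top}A^\dagger)Y=b_A(Y,X)\eta,\qquad(D_{X\eta^\top}A^\dagger)A=0 .
\end{equation}
Hence the curvature takes the value $2b_A(Y,X)\eta\eta^\top$ on the pair $X\eta^\top,Y\eta^\top$.

If (1) fails, some $\xi\ne0$ satisfies $\xi^\top g=\xi^\top$ for all $g$ in the restricted holonomy group. By the Ambrose--Singer theorem \cite[Theorem II.8.1]{KN}, $\xi^\top$ annihilates the curvature at every frame $A$ that can be reached from $A_0$ by a horizontal path. Thus $\xi^\top b_A=0$ at all these frames. If (2) fails, then $b_A=0$ for every positive $A$, as one sees by permuting the columns. So the same conclusion holds for any $\xi\neq 0$.

In both cases, \eqref{eq:dagger} shows that the non-zero covector $\lambda=\xi^\top A^\dagger$ is constant along horizontal paths from $A_0$. For a frame $A$ on such a path and any vector $v$,
\[
(\lambda\wedge\omega)(v,Ae_1,\dots,Ae_n)=\omega(A)\,\lambda(v-AA^\dagger v)=0 .
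\]
The images of these frames include all planes near the image of $A_0$. Hence $\lambda\wedge\omega_y=0$, a contradiction.
\end{proof}

The next lemma is a first-order case of Gromov's weak flexibility lemma; see \cite{Gr,BH}.

\begin{lemma}\label{lem:cut}
Let $B$ be a ball or a half-ball centered at $0$. Let $u_t$, $0\le t\le1$, be piecewise smooth maps from $B$ to a compact subset of a chart of $N$, depending smoothly on $t$. Suppose that $|Du_t|\le C$, $|\partial_tu_t(x)|\le C|x|$, and $\star u_t^*\omega\ge c>0$. Then for each $\varrho>0$ there is a smooth function $\chi$ with values in $[0,1]$, equal to $1$ near $0$ and to $0$ for $|x|\ge\varrho$, such that $x\mapsto u_{\chi(x)}(x)$ is positive. It depends on the family only through $C$, $c$, and the compact set.
\end{lemma}

\begin{proof}
For any $\eta>0$, a suitable function of $\log|x|$ has the required values and satisfies $|\nabla\chi|\le\eta/|x|$. The differential of $u_{\chi(x)}(x)$ then differs from $Du_t(x)$, with $t=\chi(x)$, by at most $C\eta$.
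\end{proof}

We use this to insert a branch point into a sheet.

\begin{lemma}\label{lem:branch}
Let $u$ be a generic sheet near $0\in\R^n$, let $\ell$ be a ray from $0$, and let $B$ be a small closed ball centered at $0$. There are linear coordinates $\R^n=\R^{n-2}\times\C$, a closed wedge $\Sigma=\R^{n-2}\times(\text{sector})$ with $\Sigma\cap\ell=\{0\}$, and a positive map $v$ such that
\begin{enumerate}
\item $v=u$ outside $\Sigma\cap B$;
\item $v=u\circ\pi$ on a smaller open ball $B'$ centered at $0$, where $\pi=\id\times\varpi$ and $\varpi\colon\C\to\C$ is a positively homogeneous PL branched cover of degree two which is the identity outside the sector.
\end{enumerate}
\end{lemma}

\begin{proof}
The rank condition on an $(n-2)$-plane is open. So we may choose coordinates such that $\ell\not\subset\R^{n-2}$ and $\Omega_A$ has rank at least four for $A=Du(0)$. Take $X,Y\in\ker A^\dagger$ with $\Omega_A(X,Y)=1$. For positively homogeneous Lipschitz maps $a,w\colon\C\to\C$, consider, in a chart of $N$,
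\[
u_{a,w}(p,z)=u(p,a(z))+\operatorname{Re}w(z)\,X+\operatorname{Im}w(z)\,Y .
\]
Its Jacobian with respect to $\omega$ is $\omega(A)J_a+J_w+o(1)$ as $(p,z)\to0$.

Choose the sector to miss $\ell$, and choose $\varpi$ to be the identity outside a smaller sector. Put $w(re^{i\theta})=r\beta(\theta)e^{i\Lambda\theta}$, where $\beta$ is a bump function supported in the sector and equal to $1$ on the smaller one. Then $J_w=\Lambda\beta^2$. Deform the pair $(\id,0)$ linearly to $(\id,w)$, then to $(\varpi,w)$, and then to $(\varpi,0)$. For large $\Lambda$ the Jacobian stays bounded below near the origin. Nothing changes outside $\Sigma$. Now apply Lemma \ref{lem:cut}.
\end{proof}

We call $\R^{n-2}\times\{0\}$ the \emph{axis}. Setting $\pi=\id$ off $B'$, we have $v=u\circ\pi$ on the complement of the compact set $(\Sigma\cap B)\setminus B'$. This complement is connected, and it remains so after the axis is removed.

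\section{Transport of area}\label{sec:transport}

A smooth map $G\colon B\times[0,k]\to N$ is a \emph{neutral homotopy} if $G^*\omega$ is the pull-back to $B\times[0,k]$ of the form $G(\cdot,0)^*\omega$. Then, for all Lipschitz maps $\pi$ into $B$ and $h$ into $[0,k]$,
\begin{equation}\label{eq:neutral}
G(\pi(\cdot),h(\cdot))^*\omega=\pi^*G(\cdot,0)^*\omega .
\end{equation}
So a neutral homotopy may be cut off arbitrarily without changing the Jacobian.

Any family $u_s$ of sheets becomes neutral after reparametrization. Let $\Xi_s$ be the flow of the vector field
\begin{equation}\label{eq:field}
-(Du_s)^\dagger\,\partial_su_s ,
\end{equation}
and put $G(\cdot,s)=u_s\circ\Xi_s$. Then $\partial_sG$ lies in the kernel of $(Du_s)^\dagger$, so $G^*\omega$ has no $ds$-component. Being closed, it is also independent of $s$.

The next proposition moves a ball along any path in a sheet. Property (ii) will allow us to leave a trail of the sheet behind it. Distances and derivatives in $S$ refer to a fixed Riemannian metric and to the affine structure.

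\begin{proposition}\label{prop:transport}
Let $u\colon S\to N$ be a sheet, $E\subset S$ compact, and $\Lambda>0$. There are $C\ge1$ and $r_1>0$ with the following property. Let $\gamma$ be a path in $E$ from $x$ to $y$ of length $\ell\le\Lambda$, and let $0<\eps<r_1$. Then there are smooth embeddings $\id=\varphi_0,\varphi_1,\dots,\varphi_k$ and $\varphi$ of $B=B(x,r_1)$ into $S$, and a neutral homotopy $G\colon B\times[0,k]\to N$, such that
\begin{enumerate}
\item[(i)] $G(\cdot,j)=u\circ\varphi_j$ for each $j$;
\item[(ii)] for each $j\ge1$ there is a non-empty open set $U_j\subset B(x,\eps)$ on which $\varphi_{j-1}=\varphi_j$ and $G(\cdot,s)$ is independent of $s\in[j-1,j]$;
\item[(iii)] $\varphi_jB(x,\eps)\subset B(\gamma(t_j),C\eps)$, where $t_0\le\dots\le t_k$ divide $\gamma$ into subpaths of length at most $\eps$;
\item[(iv)] $\varphi_k=\varphi$ outside $B(x,\eps)$, $\varphi(x)=y$, $\varphi$ preserves $u^*\omega$, and $|D\varphi|$, $|(D\varphi)^{-1}|$, and $|D^2\varphi|$ are at most $C$. If $S\subset\R^n$, then also $|D\varphi(x)-I|\le C\ell$.
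\end{enumerate}
\end{proposition}

\begin{proof}
Fix $p_0\in E$ and work in charts. Take one of the loops given by Lemma \ref{lem:hol} for $Du(p_0)$. Write a contraction of it as $Du(p_0)+B_{s,t}$, where $t=0$ gives the loop and $B_{s,t}=0$ if $t=1$ or if $s$ is near $0$ or $1$. For $p$ near $p_0$, the maps
\[
z\mapsto u(z)+B_{s,0}(z-p),\qquad0\le s\le1,
\]
form a loop of sheets on a fixed neighborhood of $p_0$. The flow of \eqref{eq:field} fixes $p$. It gives a local diffeomorphism $\Psi_p$, depending smoothly on $p$, and a neutral homotopy from $u$ to $u\circ\Psi_p$. The reversed loop gives a neutral homotopy from $u$ to $u\circ\Psi_p^{-1}$. The matrix $g(p)=D\Psi_p(p)$ equals the holonomy of the loop when $p=p_0$.

The composition $\Psi_{p+w}^{-1}\circ\Psi_p$ is the identity for $w=0$, and it sends $p$ to
\[
p+(I-g(p)^{-1})w+O(|w|^2).
\]
Compose $l$ such maps, one for each loop, taking $p$ each time to be the current image of a given point $z$. By Lemma \ref{lem:hol}(1), the final position of $z$ is a submersive function of $(w_1,\dots,w_l)$ at the origin. Thus, for $z$ near $p_0$ and small $\zeta$, there is such a composition which takes $z$ to $z+\zeta$, has $|w_i|\le C|\zeta|$, and is within $C|\zeta|$ of the identity in $C^2$ on a fixed neighborhood of $z$. By compactness the constants are uniform on $E$.

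Divide $\gamma$ into steps much shorter than $\eps$ and apply this to each step. We obtain a sequence of $k$ maps of the form $\Psi_p^{\pm1}$. Let $\varphi_j$ be the composition of the first $j$, put $\varphi=\varphi_k$, and concatenate the neutral homotopies. The deviations of the steps from the identity sum to at most $C\ell$. The chain rule therefore gives the bounds in (iv), with $r_1$ independent of $\eps$, and uniform bi-Lipschitz bounds for all $\varphi_j$. Properties (i) and (iii) follow. Moreover, the point $p$ used in the $j$th move lies in $\varphi_{j-1}B(x,\eps)$.

To obtain (ii), replace the $j$th loop by $z\mapsto u(z)+B_{s,\chi(z-p)}(z-p)$, with $\chi$ from Lemma \ref{lem:cut}. This is again a loop of sheets. It is constant near $p$ and is unchanged outside $B(p,\varrho)$. The original flow changes distances to $p$ by a bounded factor, so $\Psi_p^{\pm1}$ changes only on $B(p,C\varrho)$. For small $\varrho$, the maps $\varphi_j$ change only on a compact subset of $B(x,\eps)$, and the sets $\varphi_jB(x,\eps)$ do not change. We keep the original $\varphi$, and let $U_j$ be the preimage under the new $\varphi_{j-1}$ of a small neighborhood of $p$.
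\end{proof}

\section{The filling theorem}\label{sec:fill}

We use standard facts on PL balls, collars, regular neighborhoods, and general position from \cite{RS}.

\subsection{Regular points and doors}

Let $X$ be a compact oriented PL $n$-manifold and $f\colon X\to N$ a Lipschitz map. A point is \emph{regular} if near it $f=u\circ\pi$, where $u$ is a sheet and $\pi$ is an orientation-preserving PL chart. Sheets are immersions, so the transition between two such charts is both PL and smooth, hence affine. Thus the regular points form an affine manifold on which $f$ is a sheet. We denote by $\mu$ the measure that a sheet induces from $\omega$ and call it \emph{area}.

Let $\tau\subset X$ be an $n$-simplex, identified affinely with a simplex in $\R^n$ so that $f|_\tau$ extends to a sheet $u_\tau$. We call $\tau$ \emph{positive} or \emph{negative} according as this identification preserves or reverses the orientation. A \emph{door} of $\tau$ is a half-ball $H\subset\R^n$ with an orientation-preserving PL embedding of a neighborhood of $H$ in the half-space into $X$. We require that the embedding maps the flat face affinely into a facet of $\tau$, maps the rest of $H$ outside $\tau$, and that $f|_H$ extends to a sheet.

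\begin{lemma}\label{lem:door}
We may change $f$ on a door, near its center and not on its flat face, so that it remains a door and contains a smaller door $H$ of the following form. The half-ball $H$ lies in the coordinate space of $\tau$, its flat face is attached by the identity, and $f=u_\tau$ on $H$. It lies on the side of the facet opposite to $\tau$ if $\tau$ is positive, and on the same side if $\tau$ is negative.
\end{lemma}

\begin{proof}
Place the door on the stated side by an affine map that fixes the facet. This map preserves orientation. Then $f$ and $u_\tau$ are two sheets which agree on the flat face. At the center, the Jacobian is a linear function of the normal derivative. Hence the linear interpolation between the two sheets is positive near the center, and Lemma \ref{lem:cut} applies.
\end{proof}

\subsection{Cancellation}

The next lemma removes two balls without changing the manifold.

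\begin{lemma}\label{lem:zip}
Let $P,P'$ be disjoint $n$-balls in $\inte X$. Let $\Delta$ be an $(n-1)$-ball in the boundary of some $n$-ball in $\inte X$, and suppose that $\Delta$ is the union of $(n-1)$-balls $\Delta_1,\Delta_2$ meeting in a common $(n-2)$-face $b$. Let $\iota\colon P\cup\Delta_1\to P'\cup\Delta_2$ be a PL homeomorphism which fixes $b$, maps $\Delta_1$ onto $\Delta_2$, and maps $P$ onto $P'$ reversing the orientation. Suppose that $\Delta\cap P$ is an $(n-1)$-ball in $\partial P\cap(\Delta_1\setminus b)$ and that $\Delta\cap P'=\iota(\Delta\cap P)$.

Cut $X$ along $\Delta$ and fold each of the two banks onto itself by $\iota$. Then $P\cup P'$ becomes a ball. Remove its interior and identify the two halves of its boundary by $\iota$. The resulting manifold is PL homeomorphic to $X$ relative to $\partial X$. A map $f$ with $f\circ\iota=f$ descends to it.
\end{lemma}

\begin{proof}
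Suppose that we remove the interior of a ball from $\inte X$ and identify two complementary $(n-1)$-balls in its boundary by a homeomorphism that fixes their common boundary. Such an identification is conjugate to a reflection. So it turns a collar of the boundary sphere into a ball, and the result is homeomorphic to $X$.

Cutting along $\Delta$ produces the complement of an open ball, and the folding is an identification of this kind. The map $\iota$ reverses the orientation of $\Delta$ on $\Delta\cap P$, and it reverses the orientation of $X$ on $P$. Hence $P$ and $P'$ lie on the same bank. After folding they meet exactly in the $(n-1)$-ball $\Delta\cap P$, so their union is a ball. The second operation is then of the same kind.
\end{proof}

Below, $P$ and $\Delta$ may touch $\partial X$. In that case we attach a collar to $X$ before applying the lemma and remove it afterwards. The collar is not cut and remains embedded, so the conclusion still holds.

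\subsection{Proof of the filling theorem}

\begin{named}{Theorem \ref{thm:fill}}
Let $f\colon W\to N$ extend to a generic sheet on each $n$-simplex, for one of the two orientations, and let $\int_Wf^*\omega>0$. Then $f|_{\partial W}$ has a positive extension to $W$.
\end{named}

\begin{proof}
Choose $\delta>0$ so that the total area of the positive simplices exceeds $1+\delta$ times that of the negative ones. Fix $\vartheta>0$, small in terms of $\delta$ and $n$. Take a subdivision of $W$ which is fine in terms of $\vartheta$ and of the finitely many given sheets.

Order its $n$-simplices $\tau_1,\tau_2,\dots$ so that each one after the first shares a facet with an earlier one, as follows. First come those in one original positive simplex. Next come those in thin chains that join this simplex to all other original positive simplices. Then come the remaining positive simplices, and finally the remaining negative ones. The chains have arbitrarily small total area if the subdivision is fine.

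We may therefore assign to each negative $\tau_j$ a \emph{reserve} $D_j$ with $\mu(D_j)>(1+\delta)\mu(\tau_j)$. Here $D_j$ is a finite union of disjoint closed cubes in the interiors of earlier positive simplices, and different reserves are disjoint.

We process the simplices in order. After each step we have a manifold $X$, PL homeomorphic to $W$ relative to the boundary, and a Lipschitz map $f\colon X\to N$ with the original boundary values, such that the following hold.
\begin{enumerate}
\item[(a)] The unprocessed simplices are embedded in $X$ with disjoint interiors and are still joined along their common open facets. The map $f$ is unchanged on them and is positive on the complement of their union.
\item[(b)] Outside the unprocessed simplices there is a connected open set $O$ of regular points. It contains all cubes of unused reserves that lie in processed simplices, and $f$ is unchanged on these cubes.
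\item[(c)] Every facet between a processed and an unprocessed simplex carries a door of the latter, with interior in $O$.
\end{enumerate}
When all simplices are processed, (a) proves the theorem. We start with $O=\inte\tau_1$. To process a positive simplex, apply Lemma \ref{lem:door} and add the interior of the simplex and the flat face of the new door to $O$.

Let now $Q$ be the next simplex and suppose that it is negative. Let $D$ be its reserve, and let $u$ be the sheet of the original simplex that contains $Q$. By Lemma \ref{lem:door}, $Q$ has a door $H$ on which $f=u$. It is centered at a point $d$, lies on the same side as $Q$, and may be taken to have diameter at most $\diam Q$. Fix $d'\in\inte H$. We choose small parameters $r$, $\rho$, and $\eps$, in this order.

\smallskip
\emph{Step 1: Paths from the reserve.}
Subdivide $D$ into cubes of side at most $r$ and shrink them slightly. This gives disjoint closed cubes $\Gamma$ of total area at least $(1-\vartheta)\mu(D)$. Join a vertex $v_\Gamma$ of each to $d'$ by a path $\gamma_\Gamma$ in $O$ that avoids the other reserves and the interiors of all these cubes. Going around cubes along their boundaries increases length by a bounded factor. So the paths can be taken to have bounded length and to lie in a compact subset of $O$, both independently of $r$.

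Apply Proposition \ref{prop:transport} to $\gamma_\Gamma$ in the sheet $f|_O$. The derivative $D\varphi(v_\Gamma)$ and its inverse are bounded independently of $r$ and $\eps$. Restricting $\eps$ to a suitable sequence that tends to $0$, we may assume that this derivative converges to a linear map $L_\Gamma$ for each $\Gamma$.

\smallskip
\emph{Step 2: Pieces and cells.}
Cut $Q$ into convex \emph{pieces} $P_1,\dots,P_J$ by a cubical grid of mesh $\rho$ whose hyperplanes miss $d$. Order the pieces by the number of grid hyperplanes that separate them from $d$. Let $Z_i$ be the grid cube containing $P_i$, and let $tZ_i$ be the concentric cube of side $t\rho$.

Tile each $\Gamma$ by translates of $L_\Gamma^{-1}[0,(1+4\vartheta)\rho]^n$, and call the tiles that are contained in $\Gamma$ \emph{cells}. The transport preserves area, and the density of $\mu$ is nearly constant near $Q$ and on each $\Gamma$. Hence the area of any cell is within a factor $1+O(\vartheta)$ of that of any $Z_i$. For small $\rho$, the cells cover all but a fraction $\vartheta$ of each $\Gamma$, and $\sum_i\mu(Z_i)\le(1+\vartheta)\mu(Q)$. Since $\mu(D)>(1+\delta)\mu(Q)$, there are at least $J$ cells.

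Assign distinct cells $R_i$ to the pieces. If $R_i\subset\Gamma$, let $\lambda_i\colon R_i\to(1+4\vartheta)Z_i$ be the affine bijection with linear part $L_\Gamma$.

\smallskip
\emph{Step 3: Routes.}
In Step 4 we change $f$ so that $R_i$ contains a positively oriented copy of a closed neighborhood $T_i$ of $P_i$ in $\R^n$, on which $f=u$. Let $P_i'$ denote the copy of $P_i$. Let $X_i$ be obtained from $X$ by removing the interiors of $P_l$ and $P_l'$ for all $l\le i$ and identifying their boundaries. This auxiliary manifold contains the \emph{shells} $T_l\setminus\inte P_l$, $l\le i$.

A facet common to two removed pieces now joins their shells, which lie on opposite sides of it in $\R^n$. So its relative interior consists of regular points near which $f=u$. For small $\rho$, the facet of $P_1$ that contains $d$ joins $H$ to the shell of $P_1$ in the same way.

We choose the sets $T_i$ and a route to each piece inductively. For $i>1$, the segment from $d$ to a generic point of $P_i$ passes through $O(\diam Q/\rho)$ earlier pieces, crossing facets only. Let $F_i$ be the last facet crossed and $P_j$ the piece before it. Let $F_1$ be the facet of $P_1$ containing $d$.

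Choose a point $a_i$ in the relative interior of an $(n-2)$-face of $F_i$. Choose a half-ball $H_i$ centered at $a_i$, bounded by the hyperplane of $F_i$, on the side of $P_i$. We take it so small that it lies in $(1+\vartheta)Z_i$ and in the shell of $P_j$, or in $H$ if $i=1$, and that it meets only those faces of $P_i$ which contain $a_i$. We also take the $H_i$ pairwise disjoint. Thus $H_i$ is embedded in $X_{i-1}$ and is attached to $P_i$ along $H_i\cap F_i$. Choose $y_i\in\inte H_i\setminus P_i$. Let $T_i$ be the closed $\eta$-neighborhood of $P_i$, with $\eta$ so small that $y_i\notin T_i$ and $T_i\subset(1+\vartheta)Z_i$.

The \emph{route} of $P_i$ is a path of regular points in $X_{i-1}$, in three parts.
\begin{itemize}
\item It starts at $x_i=\lambda_i^{-1}(y_i)$. Its \emph{first leg} is the $\lambda_i$-preimage of the ray from $y_i$ that points directly away from the nearest point of $T_i$. On reaching $\partial R_i$, it continues to $v_\Gamma$, avoiding the interiors of the cells. This part has length $O(r)$.
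\item It follows $\gamma_\Gamma$ to $d'$.
\item It runs through $H$ and then through the shells of the pieces met by the segment above, going around each piece, to $y_i\in H_i$. As a path in $\R^n$, this part has length at most $C(n)\diam Q$.
\end{itemize}

\smallskip
\emph{Step 4: Copies of the pieces and of the routes.}
Apply Lemma \ref{lem:branch} at $x_i$, with the first leg as the ray. Use a ball $B_i$ so small that $\diam\lambda_iB_i$ is much less than the distance from $y_i$ to $\partial H_i\cup T_i$. Choose $c_i\ne x_i$ on the first leg so close to $x_i$ that both lifts of $[x_i,c_i]$ under $\pi$ lie in the inner ball $B'$. One lift is the segment itself. The other lies in the wedge and ends at a point $c_i'$.

Apply Proposition \ref{prop:transport} to the three parts of the route, starting from $c_i$. For the first part we use the sheet of the simplex containing $\Gamma$, for the second the sheet $f|_O$ as in Step 1, and for the third the sheet $u$. Concatenating, we obtain $G$, $\varphi_0,\dots,\varphi_k$, and $\varphi$ that satisfy (i)--(iv), with $\eps$ replaced by a constant multiple. They are defined on a ball whose radius is independent of $\rho$ and $\eps$. We have $\varphi(c_i)=y_i$ and
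\[
D\varphi(c_i)=(I+O(\diam Q))\,(L_\Gamma+o(1))\,(I+O(r)).
\]
Here the constant in the first factor depends only on $u$, the constant in the last is independent of $r$, and $o(1)$ refers to $\eps\to0$. Since $D^2\varphi$ is bounded, our choices give
\[
|D(\varphi\circ\lambda_i^{-1})-I|\le\vartheta/(10n)\qquad\text{on }(1+4\vartheta)Z_i .
\]
This has three consequences. First, $\varphi^{-1}((1+\vartheta)Z_i)\subset\lambda_i^{-1}((1+3\vartheta)Z_i)$. Second, $\varphi B_i\subset\inte H_i\setminus T_i$. Third, the set $T_i'=\varphi^{-1}T_i$ stays at a distance from the first leg that is bounded below independently of $\eps$. Indeed, $\varphi$ maps the leg beyond $c_i$ into a half-space which has $y_i$ on its boundary and is disjoint from the convex set $T_i$.

We now choose an arc $\beta_i$ in $R_i$, inside the set where $f$ factors through $\pi$, which meets the axis only at its initial point. It starts at $x_i$ and follows the second lift to $c_i'$. Staying in the lift of $B(c_i,C\eps)$ that contains $c_i'$, it then passes in order through distinct points $q_1,\dots,q_k$ with $\pi(q_j)\in U_j$.

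Define the \emph{image} of $\beta_i$ by applying $\pi$ before $q_1$, applying $\varphi_j\circ\pi$ between $q_j$ and $q_{j+1}$, and applying $\varphi_k\circ\pi$ after $q_k$. By (ii) and (iii), the image up to $q_k$ is a continuous path which follows the route within distance $O(\eps)$. For small $\eps$ it therefore lifts to a path $\alpha_i$ of regular points in $X_{i-1}$. This path starts at $x_i$ along the first leg, stays close to the route, and arrives near $y_i$ in $H_i$.

Continue $\beta_i$ from $q_k$ so that its image stays in $\inte H_i\setminus P_i$ until it reaches $a_i$ along a segment, and then ends with a short segment in $F_i$. This is possible by the connectedness noted after Lemma \ref{lem:branch}. As $n\ge3$, the continuation can avoid $\alpha_i$ and the earlier part of $\beta_i$. Extend $\alpha_i$ accordingly in $H_i$.

Choose a smooth function $h$ with values in $[0,k]$, supported in a small neighborhood of $\beta_i\cup T_i'$ and vanishing near $\alpha_i\cap R_i$. We require $h=0$ near the initial segment of $\beta_i$ and $h=k$ near $T_i'$. Near $\beta_i$ we require $h$ to be locally constant, except in a small neighborhood of each $q_j$, where it passes from $j-1$ to $j$. On the support of $h$, replace $f$ by
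\[
x\mapsto G(\pi(x),h(x)).
\]
By \eqref{eq:neutral}, the Jacobian does not change. By (i) and (ii), near $\beta_i\cup T_i'$ the new map is the composition of the relevant sheet with a map $\psi$. This map is locally of the form $\varphi_j\circ\pi$, and it equals $\varphi$ near $T_i'$.

Finally, replace $\psi$ near $\beta_i\cup T_i'$ by a secant approximation on a fine triangulation, and interpolate outside; see \cite[Sections 8--9]{Mu}. The change is small in the Lipschitz norm, so $f$ remains positive there. Now $\psi$ is PL, it is a local homeomorphism off the axis, and it is injective near $T_i'$. Adjust $T_i'$, $\beta_i$, and $\alpha_i$ slightly to the new $\psi$, with the two arcs polygonal. This gives the copy of $T_i$ required in Step 3. All changes take place in $\lambda_i^{-1}((1+3\vartheta)Z_i)$, so they do not obstruct the routes of the other pieces.

\smallskip
\emph{Step 5: Cancellation.}
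Each facet of $Q$ that is shared with an unprocessed simplex carries, in $X_J$, a door inside one of the shells. Fix such doors. Join them, the unused reserves in $O$, and the remaining old doors to $d'$ by arcs of regular points in $X_J$.

A small perturbation of $\beta_i$ induces a perturbation of $\alpha_i$. Since $n\ge3$, we may assume that all $\alpha_i$ and $\beta_i$ are embedded and pairwise disjoint, apart from the common initial point $x_i$ of each pair and the identification of their final segments in $X_J$. We may also assume that they miss the arcs just chosen and, after shrinking these, the doors.

Choose a thin PL strip $\Delta_2\cong[0,1]\times[-1,1]^{n-2}$ along $\beta_i$. Its initial edge is a ball in the axis. Near its end, its image under $\psi$ is the product of the last two segments of the image of $\beta_i$ with a small cube parallel to the $(n-2)$-face through $a_i$. Thus it meets $P_i'$ in an $(n-1)$-ball of the facet corresponding to $F_i$. Such a strip exists because a regular neighborhood of an arc is a product.

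The lifting that produced $\alpha_i$ from $\beta_i$ carries $\Delta_2$ to a strip $\Delta_1$ along $\alpha_i$ with the same initial edge. A thin thickening of $\Delta_2$ on the side facing $P_i'$ also lifts, since near the end its image lies in $H_i$. Together with a thickening of $\Delta_2$ on the other side, this lift forms an $n$-ball with $\Delta=\Delta_1\cup\Delta_2$ in its boundary. The correspondences $\Delta_1\to\Delta_2$ and $P_i\to P_i'$ agree on $\Delta_1\cap P_i$ and preserve $f$. The second reverses the orientation, because $Q$ is negative. So the hypotheses of Lemma \ref{lem:zip} hold.

Apply that lemma for $i=1,\dots,J$ in turn. We take the strips so thin that those of different pieces are disjoint and miss the chosen arcs and doors. Away from the earlier strips, the manifold reached after $i-1$ applications coincides with $X_{i-1}$, so the $i$th application is legitimate. A later piece or an unprocessed simplex touches a strip at most in codimension two and from one side, so it remains embedded.

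At the end, $Q$ has been removed, the manifold is still PL homeomorphic to $W$ relative to the boundary, and $f$ is positive off the unprocessed simplices. This is (a). The chosen arcs and doors give (b) and (c).
\end{proof}

\section{Approximation}\label{sec:approx}

We first reduce to maps that satisfy the hypothesis of Theorem \ref{thm:fill}. The following lemma is a version of Thurston's jiggling lemma \cite{Th}. Let $\mathcal K$ be a triangulation of a compact manifold $M$, or a periodic standard triangulation of $M=\R^n$. Let $\mathcal K_j$ be its $j$th edgewise subdivision \cite{EG}. Its simplices have size comparable to $1/j$ and finitely many shapes, and each vertex lies in a bounded number of them.

\begin{lemma}\label{lem:jiggle}
Let $f\colon M\to N$ be Lipschitz with relatively compact image. For all large $j$ there is a $C$-Lipschitz map $f_j$ within distance $C/j$ of $f$, with $C$ independent of $j$, which extends to a generic sheet on each $n$-simplex of $\mathcal K_j$ for one of the two orientations. For each $j$, only finitely many different maps occur on the simplices.
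\end{lemma}

\begin{proof}
By Lemma \ref{lem:hol}(2), $q_y(A)=\omega_y(A)|\Omega_A\wedge\Omega_A|^2$ is a non-zero polynomial on the frames at $y$. It depends continuously on $y$.

Embed $N$ in a Euclidean space. For each vertex $v$ we choose below a vector $\xi_v$ in the unit ball of $T_{f(v)}N$. Let $y_v$ be a point within $j^{-2}$ of $\exp(\xi_v/j)$, taken from a finite set that depends only on $j$. Define $f_j$ by interpolating the points $y_v$ affinely and projecting to $N$.

On a simplex $[v_0,\dots,v_n]$, identify the nearby tangent spaces with $T_{f(v_0)}N$ by orthogonal projection. Then
\[
j\,Df_j(v_i-v_0)=a_i+\xi_{v_i}-\xi_{v_0}+O(1/j),
\]
where the vectors $a_i$ are bounded and do not depend on the $\xi_v$. So it suffices to arrange that $|q_{f(v_0)}((a_i+\xi_{v_i}-\xi_{v_0})_i)|\ge c$ on all simplices, with $c>0$ independent of $j$.

As a polynomial in the $\xi_{v_i}$, this expression has bounded degree and norm at least some $c_0>0$. Choose the vectors $\xi_v$ one at a time. If such a polynomial has norm at least $c_k$, then substituting a value for $\xi_v$ leaves a polynomial of norm at least $c_{k+1}$, unless $\xi_v$ lies in a set whose measure tends to $0$ with $c_{k+1}/c_k$. Each vertex lies in a bounded number of simplices. Hence, for $c_0\gg c_1\gg\dots\gg c_{n+1}$, a good choice always exists, and $c=c_{n+1}$ works.
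\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:approx}]
We may assume that $f$ is Lipschitz. By a \emph{block} we mean $M$ in case (1), and a cube of the grid in case (2). Let $\eps>0$. Choose a triangulation $\mathcal K$, subdividing the blocks, such that the image of each simplex has diameter less than $\eps$.

We first redistribute the integral of $f^*\omega$ among the simplices. For $y\in N$ and $a\in\R$, there is a Lipschitz map of a half-ball into $B(y,\eps)$ which equals $y$ on the curved boundary and has $\omega$-integral $a$. Indeed, take a small sheet through $y$, wrap the flat face many times, with the appropriate sign, around a sphere through $y$ in this sheet, extend over the half-ball, and adjust the radius of the sphere. The Lipschitz constant is uniform for $y$ in a compact set and bounded $a$.

In each block choose a spanning tree of the dual graph. Precomposing with a map that collapses small balls, we make $f$ constant on a ball centered on each facet of the tree. This does not change the integrals over the blocks. On each such ball, replace $f$ by a map as above on one half and by its mirror image on the other. This moves any prescribed amount from one simplex to its neighbor. If $\partial M\ne\emptyset$, a half-ball at the boundary also lets us add any amount. So we may assume that $\int_\tau f^*\omega\ge c'>0$ for all $n$-simplices $\tau$ of $\mathcal K$. The map is still Lipschitz and has moved by $O(\eps)$.

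Apply Lemma \ref{lem:jiggle}. By Stokes' theorem, the integral over each $\tau$ changes by $O(1/j)$, so it remains positive for large $j$. Apply Theorem \ref{thm:fill} to each $\tau$, with $N$ replaced by the $\eps$-neighborhood of $f_j\tau$. The resulting positive maps agree on common faces and stay within $O(\eps)$ of the original map.

Up to translation, only finitely many maps $f_j|_\tau$ occur, and we use the same extension for equal maps. Hence the Lipschitz constants and the lower bounds for the Jacobians are uniform, and the image is relatively compact.
\end{proof}

\section{Entire curves}\label{sec:entire}

We need two published results. Let $K^n(N)\subset H^n(N;\R)$ be the span of the products of classes of positive degree.

\begin{theorem}[Heikkil\"a \cite{He}]\label{thm:He}
Let $N$ be closed, connected, and oriented, and let $0\ne[\omega]\in K^n(N)$. If there is an entire quasiregular $\omega$-curve $f$ with $\int_{\R^n}f^*\omega=\infty$, then there is a homomorphism $\Phi$ as in \eqref{eq:Phi}.
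\end{theorem}

The second is the following case of the shadowing principle. Let $N$ be closed and simply connected, with minimal model $\mathsf m\colon\mathcal M\to\Omega^*(N)$. Fix norms on the spaces of generators. The \emph{dilatation} of a homomorphism $\phi$ from $\mathcal M$ to differential forms is the least $L$ such that $\norm{\phi(v)}_\infty\le L^k|v|$ for all generators $v$ of each degree $k$.

\begin{theorem}[Manin {\cite[Theorem 4.1]{Ma}}]\label{thm:Ma}
Let $X$ be a finite $n$-dimensional simplicial complex with the standard metric. Let $\phi\colon\mathcal M\to\Omega^*(X)$ be a homomorphism of dilatation at most $L$ which is homotopic to $g_0^*\mathsf m$ for some map $g_0\colon X\to N$. Then there are a $C$-Lipschitz map $g\colon X\to N$ and a homotopy $\mathcal M\to\Omega^*(X\times[0,1])$ between $g^*\mathsf m$ and $\phi$ of dilatation at most $C$. The constant $C$ depends on $N$, the model, $n$, and $L$, but not on $X$.
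\end{theorem}

\begin{named}{Theorem \ref{thm:entire}}
Let $N$ be closed and simply connected, and suppose that $N$ is formal or $n\le4$. The following are equivalent: {\rm(1)} there is a non-constant entire quasiregular $\omega$-curve; {\rm(2)} there is a homomorphism $\Phi$ as in \eqref{eq:Phi}; {\rm(3)} positive entire curves are dense among continuous maps.
\end{named}

\begin{proof}
Clearly (3) implies (1).

Assume (1), and let $f$ be a non-constant entire curve. By \cite[Theorem 1.7]{Pa}, $[\omega]\ne0$. If $[\omega]\notin K^n(N)$, take a linear map $H^n(N;\R)\to\bigwedge^n\R^n$ that vanishes on $K^n(N)$ but not on $[\omega]$. Extending it by zero in the other positive degrees gives $\Phi$.

If $[\omega]\in K^n(N)$, then by Theorem \ref{thm:He} it suffices to show that the energy is infinite. Suppose that $\norm{Df}\in L^n(\R^n)$. Write $\omega=\sum_i\alpha_i\wedge\beta_i+d\tau$ with $\alpha_i,\beta_i$ closed and of positive degree. The forms $f^*\alpha_i$ and $f^*\beta_i$ are closed and lie in dual Lebesgue spaces. By the $L^p$ Hodge decomposition, $f^*\alpha_i$ is a limit of differentials of test forms, so $\int f^*\alpha_i\wedge f^*\beta_i=0$. Since $f^*\tau\in L^{n/(n-1)}$, cutoffs with small gradient in $L^n$ give $\int f^*d\tau=0$. Thus $\int f^*\omega=0$ and $f$ is constant, a contradiction. This proves (2).

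Assume (2). After composing with a reflection, $\Phi[\omega]=c\,dx_1\wedge\dots\wedge dx_n$ with $c>0$. We claim that there is a homomorphism of differential algebras $\phi\colon\mathcal M\to(\bigwedge^*\R^n,0)$ that induces $\Phi$. If $N$ is formal, compose $\Phi$ with a quasi-isomorphism $\mathcal M\to H^*(N;\R)$ that induces the same map on cohomology as $\mathsf m$. If $n\le4$, choose linear maps $\mathcal M^k\to H^k(N;\R)$, $k\le4$, that send cocycles to their classes. Compose them with $\Phi$ and extend by zero. The result is multiplicative, because the only products of elements of positive degree that land in degree at most four are products of cocycles of degree two.

Regard $\phi$ as taking values in the constant forms on the triangulated cube $X=[-j,j]^n$. Its dilatation is independent of $j$. The radial contraction of $X$ shows that $\phi$ is homotopic to the homomorphism induced by a constant map. Let $g_j$ be the map given by Theorem \ref{thm:Ma}.

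Write $\omega=\mathsf m(z)+d\tau$ for a cocycle $z\in\mathcal M^n$. Integrating the homotopy, applied to $z$, over $[0,1]$ shows that $g_j^*\omega-c\,dx_1\wedge\dots\wedge dx_n$ has a primitive bounded independently of $j$. A subsequence of $(g_j)$ converges locally uniformly to a Lipschitz map $g\colon\R^n\to N$. By Stokes' theorem and the weak continuity of Jacobians,
\begin{equation}\label{eq:uniform}
\Big|\int_Qg^*\omega-cR^n\Big|\le CR^{n-1}
\end{equation}
for all $R\in\Z_+$ and all cubes $Q$ of the grid $R\Z^n$.

Now let a continuous map $\R^n\to N$ and a ball be given. Since $N$ is connected, there is a Lipschitz map $f$ which is close to the given map on the ball and equals $g$ outside a larger ball. It satisfies \eqref{eq:uniform} with a larger constant $C$. For large $R$, Theorem \ref{thm:approx}(2) applies to $f$. This proves (3).
\end{proof}

\end{document}
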